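\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sech}{sech}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\vac}{{\bf 1}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\e}{\epsilon}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{de}[thm]{Definition}

\begin{document}

\begin{center}
{\Large {\bf Modularity and Rationality of\\ Unitary Vertex Operator Algebras}}
\end{center}
\begin{center}
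Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $V$ be a simple unitary vertex operator algebra. We prove that $V$ is rational if and only if its $q$-character is a modular function on a congruence subgroup. Neither $C_2$-cofiniteness nor finite generation is assumed. This is the unitary case of a conjecture of Dong and Ren, and the conjecture fails without unitarity. The two conditions are also equivalent to the $C_2$-cofiniteness of $V$ and to the finite dimensionality of Zhu's algebra. In particular, a simple unitary vertex operator algebra with the same $q$-character as the moonshine vertex operator algebra is holomorphic and $C_2$-cofinite.
\end{abstract}

\section{Introduction}

The $q$-character $\chi_V(\tau)=\tr_Vq^{L(0)-c/24}$ of a selfdual, rational, $C_2$-cofinite vertex operator algebra $V$ is a modular function on a congruence subgroup \cite{Z}, \cite{DLN}. This paper proves the converse for unitary vertex operator algebras. If $V$ is simple and unitary and the single function $\chi_V$ is modular, then $V$ is rational and $C_2$-cofinite.

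The converse was proposed by Dong and Ren \cite{DR}. They showed that $\chi_{V^G}$ is modular for every finite automorphism group $G$ of a regular selfdual $V$ of CFT type, at a time when the rationality of $V^G$ was unknown, and they made two conjectures. The first \cite[Conjecture 4.5]{DR} states that a simple vertex operator algebra is rational exactly when its $q$-character is a modular function on a congruence subgroup. The second assumes $C_2$-cofiniteness and characterizes rationality by the modular invariance of all one-point trace functions. The rationality of $V^G$ has since been proved by Riesen \cite{R} and the second conjecture by Wang and Yang \cite{WY}, both building on work of McRae \cite{Mc}. These theorems start from an algebra that is known to be $C_2$-cofinite. The first conjecture asks for finiteness to be deduced from the character alone. In that generality it is false, as an affine algebra at an admissible level shows (Remark \ref{counter}). We prove both of its directions for all simple unitary vertex operator algebras (Theorem \ref{main}).

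Since the conjecture does not assume $C_2$-cofiniteness, its direction from rationality to modularity is tied to Zhu's conjecture that rationality implies $C_2$-cofiniteness \cite{Z}; see \cite{SY} for recent results on algebras generated in low weights. Theorem \ref{main} contains the unitary case of Zhu's conjecture. A related result for conformal nets is due to Longo and Xu \cite{LX}. The problem of extracting a relation in $V/C_2(V)$ from modular differential equations for characters was studied by Gaberdiel and Keller \cite{GK}.

The main idea is the following. A primary vector $\xi$ of weight $n$ that is orthogonal to $C_2(V)$ can only couple Virasoro modules whose lowest weights add up to at least $n$. Together with the transformation law of the stress tensor, this gives a differential inequality for the two-point function of $\xi$ on the torus. On the other hand, unitarity forces the exponents in the $S$-transform of this two-point function to be controlled by those of $\chi_V(-1/\tau)$. If $\chi_V$ is modular, they lie in finitely many cosets of $\Z$. For large $n$, the differential inequality then contradicts Chebyshev's bound on the growth of a polynomial outside an interval. Applying this to $V$ and to $V\otimes V$ gives $C_2$-cofiniteness, and rationality follows with the help of \cite{WY}.

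The control of the exponents comes from reflection positivity along the second cycle of the torus, a property familiar in physics (see \cite{BCM}). We derive the form of it that we need from the modular theory of local algebras, using an operator identity of Schroer and Wiesbrock proved in \cite{BDL}. This requires the analytic conditions of \cite{CKLW}, which we verify rather than assume; see \cite{HT2} for equivalent forms of these conditions. The idea of turning a global energy bound into a local one by diffeomorphisms is due to Carpi, Tanimoto and Weiner \cite{CTW}.

One application concerns moonshine. A simple unitary vertex operator algebra is holomorphic exactly when $\chi_V(-1/\tau)=\chi_V(\tau)$. So among unitary algebras, the hypotheses of the uniqueness conjecture of Frenkel, Lepowsky and Meurman \cite{FLM} amount to the one equation $\chi_V=j-744$.

Section 2 fixes notation and states the results that we quote. Sections 3 and 4 supply the analytic tools, namely energy bounds and the positivity of the $S$-transform. The main theorem is proved in Section 5, and Section 6 treats the holomorphic case.

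\section{Basics}

We use the notions of weak, admissible and ordinary modules from \cite{DLM1}. A vertex operator algebra $V$ is \emph{rational} if every admissible module is completely reducible, and \emph{regular} if every weak module is a direct sum of irreducible ordinary modules. Let $C_2(V)$ be the span of the vectors $u_{-2}v$. It contains $u_{-k}v$ for all $k\geq2$. The quotient $R_V=V/C_2(V)$ is a graded commutative algebra with product induced by $u_{-1}v$, and $V$ is \emph{$C_2$-cofinite} if $\dim R_V<\infty$. Zhu's algebra is denoted by $A(V)$.

For homogeneous $v$ put $J_m(v)=v_{\wt v+m-1}$, and extend linearly in $v$. This operator lowers weights by $m$. For an ordinary module $M$ and $q=e^{2\pi i\tau}$ let
$$Z_M(v,\tau)=\tr_MJ_0(v)q^{L(0)-c/24},\qquad \chi_M(\tau)=Z_M(\vac,\tau).$$
As in \cite{Z}, we set $Y[v,z]=Y(v,e^z-1)e^{z\wt v}=\sum v[n]z^{-n-1}$ and $\tilde\omega=\omega-\frac{c}{24}\vac$, and write $\wt[v]$ for the corresponding weight. Saying that a character is a modular function includes the convergence of its series on the upper half plane.

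\begin{thm}\label{known} Let $V$ be a simple, selfdual vertex operator algebra of CFT type.

(1) In a weak module, the vectors killed by all $J_m(v)$ with $m>0$ form an $A(V)$-module on which the class of $\omega$ acts as $L(0)$. If $V$ is rational or $C_2$-cofinite, then $\dim A(V)<\infty$ \cite{Z}, \cite{DLM1}, \cite{DLM2}.

(2) If $V$ is $C_2$-cofinite, it has finitely many irreducible modules, and a weak module generated by an eigenvector of $L(0)$ is ordinary. Moreover, $V$ is regular if and only if it is rational and $C_2$-cofinite \cite{ABD}, \cite{Bu}, \cite{L}.

(3) If $V$ is regular, the characters of its irreducible modules are modular functions on a common congruence subgroup \cite{DLN}.
\end{thm}

The next result is Main Theorem 1.2 of \cite{WY}. The convention there differs from ours by the sign $(-1)^{\wt[v]}$, which only exchanges each module with its contragredient.

\begin{thm}\label{WY} Let $V$ be simple and $C_2$-cofinite, with irreducible modules $M^0=V,\dots,M^p$. Suppose there are constants $s_i$ such that
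\begin{equation}\label{Strace}
\tau^{-\wt[v]}Z_V(v,-1/\tau)=\sum_{i=0}^ps_iZ_{M^i}(v,\tau)
\end{equation}
for all $\tau$ and all $v$ homogeneous for $\wt[\,\cdot\,]$. Then $V$ is rational.
\end{thm}

\begin{de} A vertex operator algebra $V$ is {\em unitary} \cite{DL}, \cite{CKLW} if it has a positive definite Hermitian form $(\cdot,\cdot)$, antilinear in the first variable and with $(\vac,\vac)=1$, and an antilinear involutive automorphism $\theta$ such that $(\theta\,\cdot,\cdot)$ is an invariant bilinear form.
\end{de}

From now on $V$ is simple and unitary. Then $V$ is selfdual and of CFT type, $\theta$ is antiunitary, and
$$J_m(v)^*=J_{-m}(v^\dagger),\qquad v^\dagger=e^{L(1)}(-1)^{L(0)}\theta v.$$
If $v$ is homogeneous for $\wt[\,\cdot\,]$, then $v^\dagger=(-1)^{\wt[v]}\theta v$. We call $v$ \emph{Hermitian} if $v^\dagger=v$. Since $V$ is an orthogonal sum of irreducible Virasoro modules, it is generated by the set $\cF$ consisting of $\omega$ and the Hermitian primary vectors. We fix an orthonormal basis $\cE$ of $V$ consisting of homogeneous vectors fixed by $\theta$.

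Let $H$ be the Hilbert space completion of $V$, and $H^\infty$ the space of smooth vectors for $L(0)$. For a smooth vector field $f(s)\partial_s$ on $S^1=\R/2\pi\Z$ with Fourier coefficients $\hat f_m$, the operator $T(f)=\sum\hat f_mL(m)$ acts on $H^\infty$ and depends continuously on $f$. It is essentially selfadjoint for real $f$. These operators integrate to a projective unitary representation $U$ of ${\rm Diff}^+(S^1)$, which preserves $H^\infty$ and the closure of each Virasoro submodule. The groups $e^{itT(f)}$ act continuously on $H^\infty$ \cite{GW}, \cite{TL}.

For $f>0$ define
$$\frac1{\e_f}=\frac1{2\pi}\int_0^{2\pi}\frac{ds}{f},\qquad
c_f=\frac c{24}(\hat f_0-\e_f)-\frac c{48\pi}\int_0^{2\pi}\frac{(f')^2}f\,ds,$$
and let $\gamma_f$ be the diffeomorphism with $\gamma_f(0)=0$ and $\gamma_f'=\e_f/f$. The transformation law of the stress tensor \cite{FH} gives
\begin{equation}\label{straight}
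U(\gamma_f)T(f)U(\gamma_f)^*=\e_fL(0)+c_f.
\end{equation}
As $(f')^2\leq2\|f''\|_\infty f$, the number $c_f$ is bounded in terms of the $C^2$-norm of $f$. Taking limits gives the energy inequality of \cite{FH}:
\begin{equation}\label{qei}
T(f)\ \mbox{is bounded below whenever}\ f\geq0.
\end{equation}

\section{Energy bounds}

Let $P_n$ be the orthogonal projection onto $V_{\leq n}=\bigoplus_{k\leq n}V_k$. We need a bound on vertex operators that is uniform in the inserted vector.

\begin{prop}\label{bound} There is a constant $C$, depending only on $V$, such that
$$\|P_nY(v,1)P_n\|\leq Ce^{Cn\rho}\rho^{-d}\|v\|$$
for all $d$, all quasi-primary $v\in V_d$, all $n\geq2$ and $0<\rho\leq1/2$.
\end{prop}

The proof uses the rational correlation functions $\langle v_1(x_1)\cdots v_k(x_k)\rangle$ of \cite{FHL}. For a M\"obius transformation $g$, let $v[g]$ denote the insertion of $v$ in the local coordinate $g$. Explicitly, this is the insertion of $g'(0)^{L(0)}\exp\big(\frac{g''(0)}{2g'(0)}L(1)\big)v$ at $g(0)$. A M\"obius transformation $g_1$ acts on insertions by $v[g]\mapsto v[g_1g]$ and leaves the correlation functions unchanged. Complex conjugation of a correlation function replaces each $v[g]$ by its mirror image $(\theta v)[\bar g]$.

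Let $0<r<1$ and $\sigma(x)=r/x$. If $X$ and $X'$ are products of insertions on the unit circle, summing over intermediate states gives the convergent expansion
\begin{equation}\label{sew}
\langle X\cdot\sigma X'\rangle=\sum_{k\geq0}r^k\sum_{e\in\cE\cap V_k}\langle X\,e(0)\rangle\langle X'\,e(0)\rangle.
\end{equation}

\begin{proof}[Proof of Proposition \ref{bound}] All constants in this proof depend only on $V$. Let $\kappa(z)=i\frac{1-z}{1+z}$, with inverse $z(x)=\frac{1+ix}{1-ix}$. It maps the unit disc to the upper half plane, and $\bar\kappa(z)=\kappa(1/z)$. Hence $(a,b)=\langle(\theta a)[\bar\kappa]\,b[\kappa]\rangle$. Fix $n$ and define operators $B_x(v)$ on $V_{\leq n}$ by
$$(a,B_x(v)b)=\langle(\theta a)[\bar\kappa]\,v(x)\,b[\kappa]\rangle,\qquad B(v)=B_0(v).$$
Then $B(v)^*=B(\theta v)$, and $B_x(v)=z'(x)^dP_nY(v,z(x))P_n$ for quasi-primary $v\in V_d$.

For $\zeta=b\,(a,\cdot\,)\in\End V_{\leq n}$ put $X(\zeta)=b[\kappa]\,(\theta a)[\sigma\bar\kappa]$, and extend linearly in $\zeta$. These insertions are at $i$ and $ir$. Let $\bar X(\zeta)$ be the mirror image, and note that $\sigma X(\zeta)=\bar X(\zeta^*)$. By (\ref{sew}),
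$$\langle\bar X(\zeta_1)X(\zeta)\rangle=\tr(\zeta_1^*Q_r\zeta),\qquad Q_r\zeta=\sum_{e\in\cE}r^{\wt e}B(e)\zeta B(e).$$
The operator $Q_r$ is selfadjoint for the Hilbert--Schmidt product. Let $N(r)$ be its largest eigenvalue. Since $Q_r$ commutes with $*$, there is a selfadjoint eigenvector $\zeta$ for $N(r)$ with $\tr\zeta^2=1$. Replacing $\zeta$ by $|\zeta|$ does not decrease any $\tr(\zeta B(e)\zeta B(e))$, so we may take $\zeta\geq0$. Then
$$p_k=N(r)^{-1}r^k\sum_{e\in\cE\cap V_k}\tr(\zeta B(e)\zeta B(e))$$
is a probability distribution. Let $m=\sum kp_k$ be its mean. The function $N$ is nondecreasing and locally Lipschitz, and $rN'(r)/N(r)=m$ wherever it is differentiable.

Let $\alpha_k$ be the maximum of $\|B(v)\|$ over unit vectors $v\in V_k$. Testing $Q_r$ on projections of rank one, and splitting $v$ into real and imaginary parts for $\theta$, gives
\begin{equation}\label{alpha}
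r^k\alpha_k^2\leq2N(r).
\end{equation}

\emph{Step 1. We have $m\leq C_1(1+n\sqrt r)$ for $r\leq1/4$.} Consider the rational functions
$$t(x)=\frac{\langle\bar X(\zeta)\omega(x)X(\zeta)\rangle}{N(r)},\qquad t_1(x)=\tr(\zeta^2B_x(\omega)),\qquad t_2(x)=\frac{r^2}{x^4}\,t_1(r/x).$$
They are real on $\R$ and define quadratic differentials on the Riemann sphere. The poles of $t_1dx^2$ lie at $\pm i$, those of $t_2dx^2$ at $\pm ir$, and those of $t\,dx^2$ at these four points. Also $t\,dx^2$ is invariant under $\sigma$.

For $k\geq0$ the operator $L(k)$ preserves $V_{\leq n}$. So at $x=i$, the coefficient of $z^{-k-2}dz^2$ in $t\,dx^2$ is
$$N(r)^{-1}\tr\big(\zeta\,Q_r(L(k)\zeta)\big)=\tr(\zeta L(k)\zeta).$$
This is also its coefficient in $t_1dx^2$. By symmetry, $(t-t_1-t_2)dx^2$ has at most simple poles at all four points. Therefore
\begin{equation}\label{quad}
t(x)-t_1(x)-t_2(x)=\frac{m(1-r^2)}{(x^2+1)(x^2+r^2)}.
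\end{equation}
The constant is found by integrating against $x\,dx/2\pi i$ over $|x|=\sqrt r$. For $t$ this inserts $L(0)$ in (\ref{sew}) and gives $m$, while for $t_1$ and $t_2$ it gives $0$.

Identify $S^1$ with $\R\cup\{\infty\}$ by $x=\kappa(e^{is})=\tan(s/2)$. Choose a nonzero smooth function $0\leq f\leq1$ supported in $[1/2,2]$ with $f(x)=x^2f(1/x)$. Put $\rho=\sqrt r$ and $f_\rho(x)=\rho f(x/\rho)$. By (\ref{qei}) and dilation covariance, $T(f_\rho\partial_x)$ and $T((\rho-f_\rho)\partial_x)$ are bounded below uniformly in $\rho$. Since $T(\partial_x)\leq2L(0)$,
$$-C\leq T(f_\rho\partial_x)\leq2\rho L(0)+C.$$
After transport to the unit disc, $X(\zeta)$ defines a vector $\Phi=\sum_jY(a_j,z(ir))b_j$ in $H^\infty$ with $\|\Phi\|^2=N(r)$. As $(dz/z)^2=-ds^2$, we have
$$-\frac1{2\pi}\int f_\rho t\,dx=\frac{(\Phi,T(f_\rho\partial_x)\Phi)}{N(r)},\qquad
-\frac1{2\pi}\int f_\rho t_1\,dx=\tr(\zeta^2P_nT(f_\rho\partial_x)P_n).$$
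The symmetry of $f$ gives $\int f_\rho t_2\,dx=\int f_\rho t_1\,dx$. Integrating (\ref{quad}) against $f_\rho$ now yields
$$m\int\frac{(1-r^2)f(x)\,dx}{(rx^2+1)(x^2+r)}\leq C(1+n\rho).$$
The integral is bounded away from zero for $r\leq1/4$, which proves Step 1.

\emph{Step 2. We have $N(n^{-2})\leq C$.} Let $k_0$ be an integer larger than $4C_1$, and put $D=\max_{k\leq k_0}n^{-k}\alpha_k$. At $r=n^{-2}$, Step 1 gives $m\leq2C_1$, so $\sum_{k\leq k_0}p_k\geq1/2$. It follows that
\begin{equation}\label{boot}
N(n^{-2})\leq2D^2\dim V_{\leq k_0}.
\end{equation}
By (\ref{alpha}), $\alpha_k\leq CDn^k$ for all $k$. It remains to bound $D$.

The space $V_{\leq k_0}$ has a basis of vectors $L(-1)^jv$, where $v$ runs over a finite set of quasi-primary vectors fixed by $\theta$. Take such a $v$, of weight $d$, and set
$$u_k=\sum_{e\in\cE\cap V_k}\langle v(i)v(-i)e(0)\rangle e.$$
By (\ref{sew}), $\sum r^k\|u_k\|^2$ converges for $r<1$. Let $y=1/(2n)$ and let $b\in V_{\leq n}$ be a unit vector. Dropping the projection $P_n$ on the left and using (\ref{sew}) again, we get
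$$\|B_{iy}(v)b\|^2\leq\langle(\theta b)[\bar\kappa]\,v(-iy)v(iy)\,b[\kappa]\rangle=\sum_ky^{k-2d}(b,B(u_k)b)\leq CDn^{2d}.$$
Now $Y(v,\lambda z)=\lambda^{L(0)-d}Y(v,z)\lambda^{-L(0)}$, and $\lambda^{\pm L(0)}$ is uniformly bounded on $V_{\leq n}$ when $\log|\lambda|=O(1/n)$. Thus $\|B_x(v)\|\leq CD^{1/2}n^d$ for $|x|\leq1/n$. Cauchy's estimate gives $\|B(L(-1)^jv)\|\leq CD^{1/2}n^{d+j}$ for $j\leq k_0$. Hence $D\leq CD^{1/2}$, so $D$ is bounded independently of $n$. Step 2 follows from (\ref{boot}).

Integrating Step 1 from $r=n^{-2}$, and using monotonicity for smaller $r$, gives $N(\rho^2)\leq Ce^{Cn\rho}$ for $\rho\leq1/2$. The proposition follows from (\ref{alpha}).
\end{proof}

Taking $\rho=1/n$ gives $\|P_nY(v,1)P_n\|\leq Cn^d\|v\|$. So $V$ is energy-bounded in the sense of \cite{CKLW}, and the smeared operators $Y(v,f)=\sum\hat f_mJ_m(v)$ preserve $H^\infty$. For an open interval $I\subset S^1$, let $\cA(I)$ be the von Neumann algebra generated by the closures of the $Y(v,f)$ with $f$ supported in $I$. Let $\cA_\cF(I)$ be the algebra obtained by using only $v\in\cF$, and let $I'$ be the interior of the complement of $I$. We quote the following results.

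\begin{thm}\label{nets} Suppose that $V$ is energy-bounded and that $\cA_\cF(I)$ commutes with $\cA_\cF(I')$ for every interval $I$. Put $M=\cA((0,\pi))$.

(1) $\cA$ is a local conformal net. The vector $\vac$ is cyclic and separating for $M$, the modular conjugation is $\theta$, and $M'=\cA((-\pi,0))$ \cite[Theorem 6.8, Theorem 8.1 and its proof]{CKLW}.

(2) Let $\Delta$ be the modular operator. For each $t>0$ there is an endomorphism $\alpha$ of $M$, given by a M\"obius transformation, such that $e^{-tL(0)}\Delta^{1/4}a\vac=\Delta^{1/4}\alpha(a)\vac$ for $a\in M$ \cite[Section 2]{BDL}.

(3) The operator $e^{-tL(0)}$ is of trace class for all $t>0$ \cite[Theorem B]{HT1}.
\end{thm}

Part (3) is needed only when the convergence of $\chi_V$ is not part of the hypothesis.

\begin{lem}\label{local} The hypothesis of Theorem \ref{nets} holds.
\end{lem}

\begin{proof} Let $v\in\cF$ have weight $d$, and let $f$ be supported in $I$. After a rotation, the support lies in an interval $[-a,a]\subset I$. For $0<\e\leq1$ put $f_\e(s)=\e^{d-1}f(s/\e)$, supported in $[-\e a,\e a]$. Let $\Lambda=1+\e L(0)$ and $k=d+1$.

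Decompose vectors according to the spectral intervals $j\leq\Lambda<j+1$. Proposition \ref{bound} and the Cauchy--Schwarz inequality give $\|\Lambda^{-k}Y(v,1)\Lambda^{-k}\|\leq C\e^{-d}$, with $C$ independent of $\e$. By rotation covariance, $\|\Lambda^{-k}Y(v,f_\e)\Lambda^{-k}\|\leq C\|f\|_1$. Since $[\Lambda,Y(v,f_\e)]=iY(v,(f')_\e)$, we can move the factors $\Lambda$ to the right and obtain
\begin{equation}\label{oneside}
\sup_{0<\e\leq1}\|Y(v,f_\e)\Lambda^{-2k}\|<\infty.
\end{equation}

Choose a smooth function $0\leq g\leq1$ supported in $I$ and equal to $1$ on $[-a,a]$. For $0<\delta<1$ let $g_\delta=\delta+(1-\delta)g$. The diffeomorphism $\gamma_{g_\delta}$ is multiplication by $\e=\e_{g_\delta}\leq1$ on $[-a,a]$. So $U(\gamma_{g_\delta})$ conjugates $Y(v,f)$ to $Y(v,f_\e)$ \cite[Proposition 6.4]{CKLW}; for $v=\omega$ this holds up to an additive scalar that is bounded in $\e$. Apply (\ref{straight}) and (\ref{oneside}), and let $\delta\to0$ along a sequence for which $c_{g_\delta}$ converges. We get constants $C$ and $\lambda$ with
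\begin{equation}\label{localbound}
\|Y(v,f)b\|\leq C\|(T(g)+\lambda)^{2k}b\|\qquad(b\in H^\infty).
\end{equation}

Let $R_t=\int\varphi(u)e^{ituT(g)}du$ for $t>0$, where $\varphi\in C_c^\infty(\R)$ has integral $1$. This is a Schwartz function of $T(g)$. By (\ref{localbound}), $Y(v,f)R_t$ is bounded, and $Y(v,f)R_tb\to Y(v,f)b$ as $t\to0$ for $b\in H^\infty$. The operators $R_t$ and $Y(v,f)R_t$ and their adjoints preserve $H^\infty$, and commute there with the generators of $\cA_\cF(I')$. So they commute with $\cA_\cF(I')$. For $x\in\cA_\cF(I')$ and $b\in H^\infty$ we therefore have
$$R_txb\to xb,\qquad\overline{Y(v,f)}R_txb=xY(v,f)R_tb\to xY(v,f)b.$$
Thus $x$ commutes with the closed operator $\overline{Y(v,f)}$.
\end{proof}

\section{Positivity of the modular transformation}

Put $X(v,z)=\sum_mJ_m(v)e^{-2\pi imz}$. By the results of Section 3, the trace
$$S((v_1,z_1),\dots,(v_k,z_k);\tau)=\tr_VX(v_1,z_1)\cdots X(v_k,z_k)q^{L(0)-c/24}$$
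converges in the domain
\begin{equation}\label{domain}
\im z_1<\cdots<\im z_k<\im z_1+\im\tau.
\end{equation}
Zhu's recursion formulas \cite[Section 4]{Z} need no finiteness hypothesis once convergence is known. They extend $S$ to a symmetric function of the pairs $(v_j,z_j)$, elliptic in each $z_j$ for the lattice $\Z+\Z\tau$, with poles only where two points coincide. Its Laurent expansion at $z_1=z_2$ is obtained by replacing the first two pairs with $(Y[v_1,2\pi i(z_1-z_2)]v_2,z_2)$. The transformed functions
$$\tilde S((v_1,z_1),\dots;\tau)=\tau^{-\sum\wt[v_j]}S((v_1,z_1/\tau),\dots;-1/\tau)$$
have the same properties.

If the $z_j$ lie in the period parallelogram with corner $w$, then
\begin{equation}\label{ward}
\int_w^{w+1}S((\tilde\omega,z),(v_1,z_1),\dots;\tau)\,dz=\frac1{2\pi i}\partial_\tau S((v_1,z_1),\dots;\tau).
\end{equation}
Integrating $zS((\tilde\omega,z),\dots)$ around the parallelogram shows that the corresponding integral from $w$ to $w+\tau$ equals $\frac1{2\pi i}\big(\tau\partial_\tau+\sum(\wt[v_j]+z_j\partial_{z_j})\big)S$. This says precisely that $\tilde S$ also satisfies (\ref{ward}).

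Let $\cU$ be the free associative algebra on symbols $J_m(v)$, linear in $v$, with the involution $J_m(v)^*=J_{-m}(v^\dagger)$. We give $J_m(v)$ degree $m$ and write $L(m)$ for $J_m(\omega)$. Define a linear form $\phi_\tau$ on $\cU$ by letting $\phi_\tau(J_{m_1}(v_1)\cdots J_{m_k}(v_k))$ be the coefficient of $\prod e^{-2\pi im_jz_j}$ in the Fourier expansion of $\tilde S$ on (\ref{domain}). In particular $\phi_\tau(1)=\chi_V(-1/\tau)$. Ellipticity and (\ref{ward}) give
\begin{equation}\label{kms}
\phi_\tau(xJ_m(v))=q^m\phi_\tau(J_m(v)x),\qquad\phi_\tau(xL(0))=\Big(q\partial_q+\frac c{24}\Big)\phi_\tau(x).
\end{equation}

\begin{lem}\label{positive} If $\tau$ is purely imaginary, then $\phi_\tau(x^*x)\geq0$ for all $x\in\cU$.
\end{lem}

\begin{proof} We use the notation of Theorem \ref{nets}. The algebra $M\bar\otimes M'$ with the vector $\vac\otimes\vac$ has modular operator $\Delta\otimes\Delta^{-1}$ and conjugation $\theta\otimes\theta$. Its natural cone $\mathcal P$ is selfdual, and is preserved by $\theta a\theta a\otimes1$ for $a\in M$ \cite[Section 2.5.4]{BR}. By Kaplansky's density theorem, $\mathcal P$ is the closure of the set of vectors
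$$\Xi=\sum_{i,j}\Delta^{1/4}a_i^*a_j\vac\otimes\theta\Delta^{1/4}b_i^*b_j\vac,\qquad a_i,b_i\in M.$$
For $t>0$ let $\Psi=\sum_{e\in\cE}\exp(-t\wt e)\,e\otimes e\in H\otimes H$. Theorem \ref{nets}(2) gives
$$(\Psi,\Xi)=\sum_{i,j}(\Delta^{1/2}b_i^*b_j\vac,\alpha(a_i^*a_j)\vac)=\Big\|\sum_j\alpha(a_j)\theta b_j\vac\Big\|^2\geq0.$$
Thus $\Psi\in\mathcal P$, and for every $a\in M$,
\begin{equation}\label{rp}
\tr\big(\theta a\theta a\,e^{-2tL(0)}\big)=(\Psi,(\theta a\theta a\otimes1)\Psi)\geq0.
\end{equation}

Next let $a$ be a polynomial in smeared operators supported in $(0,\pi)$. Averages of elements of $M'$ over small rotations, with smooth weights, preserve $H^\infty$ and commute with $a$ there. Hence the closure $\bar a$ is affiliated with $M$. Apply (\ref{rp}) to $\bar a\,1_{[0,j]}(|\bar a|)$ and let $j\to\infty$. By the energy bounds and dominated convergence, the trace in (\ref{rp}) is nonnegative for $a$ itself.

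Fix $\tau=iL$ and take $t=\pi/L$. Consider finite lists $P=((v_j,u_j))_j$, possibly empty, where the $u_j$ are distinct points of the cylinder $\{0<\re u<1/2\}/(i/L)\Z$. Put $\bar P=((\theta v_j,-\bar u_j))_j$. Letting the test functions tend to point masses, we see that the kernel $S(\bar P_1,P_2;i/L)$ is positive semidefinite on lists with real points. The kernel is antiholomorphic in the points of $P_1$ and holomorphic in those of $P_2$. So the matrices of its Taylor coefficients at real lists are positive semidefinite, and Taylor expansion extends positivity to polydiscs about these lists. The configuration spaces are connected, so repeating this along paths gives positivity on all lists.

Finally, write the monomials of $x$ as integrals over circles in $0<\im z<L/2$, and those of $x^*$ over the conjugate circles. If $u=z/\tau$, then $0<\re u<1/2$ and $\bar z/\tau=-\bar u$. Moreover $\tau^{-\wt[v]}v^\dagger=\theta(\tau^{-\wt[v]}v)$. Hence $\phi_\tau(x^*x)$ is the integral of the above kernel against a measure and its conjugate, and is nonnegative.
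\end{proof}

\begin{prop}\label{measure} There are unique complex measures $\mu_x$ on $[0,\infty)$, linear in $x\in\cU$, such that
$$\phi_\tau(x)=\int q^{h-c/24}\,d\mu_x(h),$$
with absolute convergence for all $\tau$. The measure $\nu=\mu_1$ is positive, and every $\mu_x$ is absolutely continuous with respect to $\nu$.

For a bounded Borel set $D\subset\R$, the form $(x,y)\mapsto\mu_{x^*y}(D)$ on $\cU$ is positive semidefinite. The quotient $W_D$ of $\cU$ by its radical is a weak $V$-module, and the image $w_D$ of $1$ is killed by all monomials of degree greater than $\sup D$.
\end{prop}

\begin{proof} Put $q=e^{-u}$ and $\Phi(u)=q^{c/24}\phi_\tau(x^*x)$. Apply Lemma \ref{positive} to $xp(L(0))$ for polynomials $p$. By (\ref{kms}), the numbers $(-1)^k\Phi^{(k)}(1)$ form a Hamburger moment sequence. Since $\Phi$ is analytic, it is near $u=1$ the Laplace transform of a positive measure on $\R$. A finite endpoint of the interval of convergence of such a transform is a singular point \cite{W}. So the representation holds for all $\re u>0$.

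Polarization now defines $\mu_x$ for all $x$, with $\mu_{x^*x}\geq0$. The Cauchy--Schwarz inequality $|\mu_{x^*y}(D)|^2\leq\mu_{x^*x}(D)\mu_{y^*y}(D)$ gives absolute continuity. For imaginary $\tau$ it also gives
\begin{equation}\label{variation}
\int q^{h-c/24}\,d|\mu_{x^*y}|\leq\phi_\tau(x^*x)^{1/2}\phi_\tau(y^*y)^{1/2}.
\end{equation}
By uniqueness of Laplace transforms, (\ref{kms}) becomes
\begin{equation}\label{shift}
\mu_{xJ_m(v)}(D)=\mu_{J_m(v)x}(D-m),\qquad d\mu_{xL(0)}=h\,d\mu_x.
\end{equation}

In the variables $e^{2\pi iz_j}$, the Laurent expansion of $\tilde S$ is the usual operator product expansion. So the residue theorem shows that the relations
$$\sum_{j\geq0}\binom mj(a_{l+j}b)_{m+n-j}=\sum_{j\geq0}(-1)^j\binom lj\big(a_{m+l-j}b_{n+j}-(-1)^lb_{n+l-j}a_{m+j}\big)$$
hold when inserted termwise in $\phi_\tau(x\,\cdot\,y)$, for any $x,y\in\cU$. So does $J_m(\vac)=\delta_{m,0}$. The numbers $\phi_\tau(y^*J_k(v)^*J_k(v)y)$ decay exponentially as $k\to+\infty$, being Fourier coefficients on the domain (\ref{domain}). By (\ref{variation}), the corresponding series of measures converge in weighted total variation. Hence the relations hold in $\mu_{x\,\cdot\,y}(D)$ as well.

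Let $\mu=\mu_{L(-1)L(1)}$, a positive measure. From (\ref{shift}) and $[L(1),L(-1)]=2L(0)$ we get
$$\mu(D+1)=\mu(D)+2\int_Dh\,d\nu.$$
If $D\subset(-\infty,0)$, this implies $\mu(D-j)\geq\mu(D)\geq2\int_D|h|\,d\nu$ for all $j\geq0$. But $\mu(D-j)\to0$, since the Laplace transform of $\mu$ converges. So $\nu$, and with it every $\mu_x$, is supported in $[0,\infty)$.

Finally, if $x$ is a monomial of degree $m>\sup D$, then $\mu_{x^*x}(D)=\mu_{xx^*}(D-m)=0$. This proves the assertion about $w_D$ and the truncation axiom. The relations above are then the remaining axioms of a weak module.
\end{proof}

We say that $V$ has \emph{finitely many exponents} if $\nu$ is supported on finitely many cosets of $\Z$.

\begin{lem}\label{exponents} $V$ has finitely many exponents in each of the following cases:

(1) the functions $\chi_V(\gamma\tau)$, $\gamma\in SL(2,\Z)$, span a finite dimensional space;

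(2) $A(V)$ is finite dimensional.
\end{lem}

\begin{proof} (1) The functions $\phi_{\tau+j}(1)$, $j\geq0$, are linearly dependent. So there is a nonzero polynomial $p$ such that $p(e^{2\pi ih})\,d\nu(h)$ has zero Laplace transform. Then $\nu$ is supported on the zeros of $p(e^{2\pi ih})$.

(2) Let $p$ be a nonzero polynomial that kills the class of $\omega$ in $A(V)$, and let $\Sigma$ be its set of roots. In a weak module, let $\Omega_j$ be the space of vectors killed by all monomials of degree greater than $j$. Define
$$p_0=p,\qquad p_j(h)=p(h)\prod_{m=1}^jp_{j-1}(h-m).$$
We claim that $p_j(L(0))\Omega_j=0$. For $j=0$ this is Theorem \ref{known}(1). For $j>0$, the operator $J_m(v)$ maps $\Omega_j$ into $\Omega_{j-1}$ if $m\geq1$, and to zero if $m>j$. By induction, all these operators kill $\prod_mp_{j-1}(L(0)-m)\Omega_j$, and Theorem \ref{known}(1) applies again.

Taking $D=[0,j]$ gives $\int_D|p_j|^2d\nu=\|p_j(L(0))w_D\|^2=0$. So $\nu$ is supported in $\Sigma+\Z$.
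\end{proof}

\begin{lem}\label{traces} If $V$ is $C_2$-cofinite, then (\ref{Strace}) holds with $s_i\geq0$. If $s_i\neq0$, then $M^i$ has a positive definite invariant Hermitian form.
\end{lem}

\begin{proof} By Lemma \ref{exponents}(2), the support of $\nu$ is discrete. For real $h$, the module $W_{\{h\}}$ is generated by a vector of weight $h$. It is therefore ordinary. It carries a positive definite invariant form, so it is a finite orthogonal sum of irreducible modules. Hence for $x$ of degree zero,
$$\mu_x(\{h\})=(w_{\{h\}},xw_{\{h\}})=\sum_i\tr_{M^i_h}(E_{i,h}x).$$
Here $E_{i,h}\in\End M^i_h$ is positive semidefinite if $M^i$ occurs in $W_{\{h\}}$, and is zero otherwise.

By Jacobson's density theorem, the elements of degree $m$ in $\cU$ give all of $\bigoplus_i\Hom(M^i_h,M^i_{h-m})$. So (\ref{shift}) implies $yE_{i,h}=E_{i,h-m}y$ for every $y\in\Hom(M^i_h,M^i_{h-m})$. It follows that $E_{i,h}$ is a scalar $s_i$ independent of $h$. Take $x=J_0(v)$ and sum over $h$.
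\end{proof}

\section{Modularity and rationality}

The main result of the paper is the following.

\begin{thm}\label{main} For a simple unitary vertex operator algebra $V$, the following are equivalent.

(1) $V$ is rational.

(2) $\chi_V$ is a modular function on a congruence subgroup.

(3) The characters of all irreducible $V$-modules are modular functions on a common congruence subgroup.

(4) The functions $\chi_V(\gamma\tau)$, $\gamma\in SL(2,\Z)$, span a finite dimensional space.

(5) $A(V)$ is finite dimensional.

(6) $V$ is $C_2$-cofinite.

(7) $V$ is regular.
\end{thm}

The essential point is that finitely many exponents force $C_2$-cofiniteness. Let $\mathcal N_n$ be the set of Hermitian unit vectors in $V_n$ orthogonal to $C_2(V)+L(-2)V$. Since $L(-1)V\subset C_2(V)$, such vectors are killed by $L(1)$ and $L(2)$, so they are primary. The space $C_2(V)+L(-2)V$ is stable under $\theta$. Thus $\mathcal N_n$ is nonempty exactly when $R_V/\omega R_V$ is nonzero in weight $n$.

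For $\xi\in\mathcal N_n$ and $\re y>0$ put
$$K=e^{-yL(0)}Y(\xi,1)e^{-yL(0)},\qquad F_\xi(y)=\tr K^2=\sum_{i,j}e^{-2y(i+j)}\|\xi_{ij}\|_2^2,$$
where $\xi_{ij}:V_j\to V_i$ is a component of $Y(\xi,1)$ and $\|\cdot\|_2$ is the Hilbert--Schmidt norm. For $y>0$ and $n\geq1$ we have
\begin{equation}\label{Fbounds}
e^{-2yn}\leq F_\xi(y)\leq C(y)^n,
\end{equation}
with $C(y)$ independent of $\xi$ and $n$. The lower bound is the term $i=n$, $j=0$. The upper bound follows from the convergence of $\chi_V$ and Proposition \ref{bound}, with $\rho$ so small that $2C\rho\leq y$.

\begin{lem}\label{key} Let $0<y_1<y_2$. For all sufficiently large $n$ and all $\xi\in\mathcal N_n$,
$$-\frac d{dy}\log\big(y^{2n}F_\xi(y)\big)\geq\frac n{10}\qquad(y_1\leq y\leq y_2).$$
\end{lem}

\begin{proof} The operator $K$ is selfadjoint. Write $\langle B\rangle=\tr(KBK)/\tr K^2$. Since $\xi$ is primary,
\begin{equation}\label{primary}
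[L(k)-L(0),Y(\xi,1)]=knY(\xi,1).
\end{equation}

Let $V^{(i)}$ be the sum of the irreducible Virasoro submodules of lowest weight $i$. Suppose $i+j<n$, and let $a\in V_i$ and $b\in V_j$ be primary. The component of weight $n$ in $Y(a,1)b$ is $a_{i+j-n-1}b$, which lies in $C_2(V)$. By the symmetry of three-point functions,
$$(\theta a,Y(\xi,1)b)=\pm(\xi,Y(a,1)b)=0.$$
Relation (\ref{primary}) reduces matrix elements between descendants to those between primaries. So $K$ has no component from $V^{(j)}$ to $V^{(i)}$ unless $i+j\geq n$.

Let $\mathsf h$ be the operator that acts as $i$ on $V^{(i)}$. As $K$ is selfadjoint, the preceding paragraph gives $\langle\mathsf h\rangle\geq n/2$. Now $\mathsf h\leq L(0)$, and $\mathsf h$ commutes with ${\rm Diff}^+(S^1)$. So (\ref{straight}) gives $T(f)\geq\e_f\mathsf h+c_f$ for every $f>0$, and hence
\begin{equation}\label{lower}
\langle T(f)\rangle\geq\frac n2\,\e_f+c_f.
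\end{equation}

We next compute $\langle T(f)\rangle$. From (\ref{primary}),
$$e^{ky}L(k)K-e^{-ky}KL(k)=[L(0),K]+knK.$$
Multiplying by $K$ and taking the trace gives
$$\langle L(k)\rangle=\frac{nk}{2\sinh ky}\qquad(k\neq0).$$
Define $\beta$ by $\langle L(0)\rangle=n(\frac1{2y}+\beta)$. Since $F_\xi'/F_\xi=-4\langle L(0)\rangle$, the left side of the inequality in the lemma is $4n\beta$. Poisson summation gives
$$\langle T(f)\rangle=\frac n{2\pi}\int_0^{2\pi}f(s)(w_y(s)+\beta)\,ds,\qquad
w_y(s)=\sum_{j\in\Z}\Big(\frac\pi{2y}\sech\frac{\pi(s+2\pi j)}{2y}\Big)^2.$$

Suppose that $\beta\leq1/25$, and take $f=(w_y+1/25)^{-1/2}$. By subadditivity of the square root,
$$\frac1{\e_f}=\frac1{2\pi}\int_0^{2\pi}\sqrt{w_y+1/25}\,ds\leq\frac15+\frac1{2\pi}\int_\R\frac\pi{2y}\sech\frac{\pi s}{2y}\,ds=\frac7{10}.$$
Therefore $\langle T(f)\rangle\leq n/\e_f\leq7n/10$, whereas (\ref{lower}) gives $\langle T(f)\rangle\geq5n/7+c_f$. This forces $n\leq-70c_f$. The number $c_f$ depends only on $c$ and $y$, and is continuous in $y$. So for large $n$ we have $\beta>1/25$ throughout $[y_1,y_2]$, and the lemma follows.
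\end{proof}

The next lemma combines Chebyshev's inequality with a comparison principle for exponential sums of the kind found in \cite[Chapter 3]{BE}. We include the short proof.

\begin{lem}\label{cheb} Let $l,R>0$ and let $\lambda_0<\cdots<\lambda_m$ be real numbers with $\lambda_j\geq j/l-1$. Every function $P(u)=\sum_ja_je^{-\lambda_ju}$ satisfies
$$|P(2R)|\leq e^{2R}\Big(\coth\frac R{4l}\Big)^m\max_{0\leq u\leq R}|P(u)|.$$
\end{lem}

\begin{proof} By Descartes' rule, a nonzero real exponential sum with $k+1$ terms has at most $k$ real zeros, counted with multiplicity. If it has $k$ zeros, its coefficients alternate strictly in sign. Fix nodes $u_0<\cdots<u_m$ in $[0,R]$, and let $\ell_i$ be the sum with the given exponents such that $\ell_i(u_j)=\delta_{ij}$. Then $P=\sum P(u_i)\ell_i$.

We claim that $|\ell_i(2R)|$ increases when one exponent $\lambda_k$ is lowered without changing the order. Let $\tilde\ell_i$ be the new function. Multiply both functions by a sign so that the coefficient of the smallest exponent in $\ell_i$ is positive. Then $\ell_i>0$ to the right of $u_m$, and the coefficient of $e^{-\lambda_ku}$ has sign $(-1)^k$. The difference $\ell_i-\tilde\ell_i$ has $m+2$ terms and $m+1$ zeros, and in it $\lambda_k$ has index $k+1$. So its first coefficient is negative, and $0<\ell_i<\tilde\ell_i$ to the right of $u_m$. This proves the claim.

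Lowering the exponents in turn, starting with $\lambda_0$, it suffices to bound $\sum|\ell_i(2R)|$ when $\lambda_j=j/l-1$. In that case $\ell_i(u)=e^{u-u_i}L_i(e^{-u/l})$, where the $L_i$ are the Lagrange polynomials for nodes in $[\delta,1]$ and $\delta=e^{-R/l}$. Choose as nodes the extremal points of the Chebyshev polynomial of degree $m$ for $[\delta,1]$. Then $\sum|L_i(\delta^2)|$ is the absolute value of this polynomial at $\delta^2$. That is at most its absolute value at $0$, which is at most
$$\Big(\frac{1+\sqrt\delta}{1-\sqrt\delta}\Big)^m=\Big(\coth\frac R{4l}\Big)^m.$$
As $e^{2R-u_i}\leq e^{2R}$, the lemma follows.
\end{proof}

\begin{prop}\label{c2} If $V$ has finitely many exponents, then $V$ is $C_2$-cofinite.
\end{prop}

\begin{proof} The support of $\nu$ lies in $\Sigma=\{h_1,\dots,h_l\}+\Z_{\geq0}$ for some distinct $h_j\in[0,1)$. We first show that $\mathcal N_n$ is empty for large $n$. Suppose not, and take $\xi\in\mathcal N_n$ for arbitrarily large $n$. For $\re u>0$ put $q=e^{-u}$, $\tau=iu/2\pi$ and $y=\pi^2/u$, and define
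\begin{equation}\label{G}
G(u)=(-1)^nq^{c/24}\tilde S((\xi,0),(\xi,\tfrac12);\tau)=e^{cy/6-cu/24}\Big(\frac{2y}\pi\Big)^{2n}F_\xi(y).
\end{equation}

The elliptic function $z\mapsto\tilde S((\xi,z),(\xi,0);\tau)$ is determined by its principal part and constant term at $0$. Their coefficients are constant multiples of the functions $\phi_\tau(J_0(\xi[j]\xi))$, $j\geq-1$. So its value at $z=1/2$ is a finite combination of these functions, with coefficients formed from the values $\wp^{(k)}(1/2,\tau)$ and Eisenstein series. These coefficients are power series in $q$. By Proposition \ref{measure},
$$G(u)=\sum_{\lambda\in\Sigma}a_\lambda e^{-\lambda u},$$
with absolute convergence for $\re u>0$.

Since $|F_\xi(y)|\leq F_\xi(\re y)$, the bound (\ref{Fbounds}) gives $|G(1+is)|\leq C^n$ for $0\leq s\leq2\pi l$. By inverting a Vandermonde matrix, the part of $G$ with exponents in $h_j+\Z$ is a fixed linear combination of the functions $G(u+2\pi ik)$, $0\leq k<l$. Cauchy's estimate then gives
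$$|a_\lambda|\leq C^ne^\lambda,$$
with $C$ independent of $n$ and $\xi$. For $u\geq R\geq2$, the terms with $\lambda>n$ therefore contribute at most $2lC^ne^{-n(R-1)}$ in absolute value. On the other hand, (\ref{Fbounds}) gives
$$G(2R)\geq e^{-cR/12}(\pi/R)^{2n}e^{-\pi^2n/R}.$$
Fix $R\geq2$ so large that $Ce^{1-R}<(\pi/R)^2e^{-\pi^2/R}$ and
\begin{equation}\label{R}
l\log\coth\frac R{4l}<\frac1{12R}.
\end{equation}
For large $n$, the terms with $\lambda>n$ then contribute at most $G(2R)$ on $[R,\infty)$.

By Lemma \ref{key} and (\ref{G}), for large $n$ we have $(\log G)'(u)\geq n/(2u^2)$ on $[R,3R]$. So $G$ is positive and increasing there, and
\begin{equation}\label{growth}
G(3R)\geq e^{n/(12R)}G(2R).
\end{equation}
Let $P(u)=\sum_{\lambda\leq n}a_\lambda e^{-\lambda(u+R)}$. It has at most $l(n+1)$ terms, its exponents satisfy the hypothesis of Lemma \ref{cheb}, and $|P|\leq2G(2R)$ on $[0,R]$. Hence
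$$G(3R)\leq|P(2R)|+G(2R)\leq3e^{2R}\Big(\coth\frac R{4l}\Big)^{l(n+1)}G(2R).$$
For large $n$ this contradicts (\ref{R}) and (\ref{growth}). We have shown that $R_V/\omega R_V$ is finite dimensional. So $R_V$ is a finitely generated graded module over the polynomial ring $\C[\omega]$.

The algebra $V\otimes V$ is simple and unitary. Its measure is the convolution $\nu*\nu$, so it too has finitely many exponents. Since $R_{V\otimes V}=R_V\otimes R_V$, the quotient of $R_V\otimes R_V$ by the ideal generated by $\omega\otimes1+1\otimes\omega$ is finite dimensional. If $R_V$ were infinite dimensional, it would have a free direct summand of rank one over $\C[\omega]$. This quotient would then have the infinite dimensional summand $\C[\omega_1,\omega_2]/(\omega_1+\omega_2)$. So $\dim R_V<\infty$.
\end{proof}

{\bf Proof of Theorem \ref{main}:} By Theorem \ref{known}, (7) implies (1), (3) and (6), and each of (1) and (6) implies (5). Clearly (3) implies (2), and (2) implies (4). Assume (4) or (5). By Lemma \ref{exponents} and Proposition \ref{c2}, $V$ is $C_2$-cofinite. By Lemma \ref{traces} and Theorem \ref{WY}, $V$ is rational. So $V$ is regular, which is (7). \qed
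\vspace{0.5cm}

\begin{coro} A simple unitary vertex operator algebra $V$ is regular in each of the following cases:

(1) $\chi_V$ is a linear combination of characters of irreducible modules of simple, selfdual, regular vertex operator algebras of CFT type;

(2) $\chi_V$ satisfies a nonzero modular linear differential equation of weight zero for $SL(2,\Z)$.
\end{coro}

\begin{proof} In both cases $\chi_V$ lies in a finite dimensional space of functions stable under $SL(2,\Z)$.
\end{proof}

Theorem \ref{main} also completes, in the unitary case, the approach to orbifolds proposed in \cite{DR}. Let $V$ be regular and let $G$ be a finite group of unitary automorphisms. Then $V^G$ is simple and unitary, and $\chi_{V^G}$ is modular by \cite[Corollary 4.4]{DR}. So $V^G$ is regular. This conclusion is known without unitarity \cite{R}.

\begin{rem}\label{counter} {\rm Unitarity cannot be dropped from Theorem \ref{main}. The simple affine vertex operator algebra of $sl_2$ at level $-4/3$ is selfdual and of CFT type. Its character is $(\eta(3\tau)/\eta(\tau))^3$ \cite{KW}, a modular function on a congruence subgroup. It is its own only irreducible ordinary module, but it has infinitely many irreducible admissible modules \cite{AM}. So it satisfies (2) and (3) and is not rational.}
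\end{rem}

\section{Holomorphic vertex operator algebras}

A vertex operator algebra is \emph{holomorphic} when it is rational and every irreducible module is isomorphic to the algebra. For unitary algebras this too can be read from the character.

\begin{prop}\label{holo} A simple unitary vertex operator algebra $V$ is holomorphic if and only if $\chi_V(-1/\tau)=\chi_V(\tau)$. In this case $V$ is $C_2$-cofinite.
\end{prop}

\begin{proof} The map $\tau\mapsto\tau+1$ multiplies $\chi_V$ by a scalar. So under either condition, $V$ is regular by Theorem \ref{main}. Lemma \ref{traces} gives $\chi_V(-1/\tau)=\sum s_i\chi_{M^i}(\tau)$ with $s_i\geq0$. If $V$ is holomorphic, there is only one term, and setting $\tau=i$ shows that $s_0=1$.

Conversely, suppose $\chi_V=\sum s_i\chi_{M^i}$. If $s_i\neq0$, then $M^i$ has a positive definite invariant form. A vector of weight zero in $M^i$ is then killed by $L(-1)$, so a nonzero one exists only when $M^i\cong V$. Comparing the coefficients of $q^{-c/24}$ gives $s_0=1$. By positivity all other $s_i$ vanish. But the $s_i$ form the vacuum row of the $S$-matrix of $V$, which has no zero entry \cite{H}. So $V$ is the only irreducible module.
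\end{proof}

\begin{coro} Let $V$ be a simple unitary vertex operator algebra with
$$\chi_V=j-744=q^{-1}+196884q+\cdots.$$
Then $V$ is holomorphic and $C_2$-cofinite, with $c=24$ and $V_1=0$. For any finite automorphism group $G$ of $V$, there is a unique irreducible $g$-twisted module for each $g\in G$, and the generalized McKay--Thompson series of all commuting pairs in $G$ are modular functions on a congruence subgroup.
\end{coro}

\begin{proof} The first assertion follows from Proposition \ref{holo}. It allows us to apply \cite[Section 5]{DR}, which gives the second.
\end{proof}

Frenkel, Lepowsky and Meurman \cite{FLM} conjectured that the moonshine vertex operator algebra $V^\natural$ is the only holomorphic vertex operator algebra with $c=24$ and $V_1=0$. We do not prove this. By Proposition \ref{holo}, its unitary case is equivalent to the statement that $V^\natural$ is determined, among all simple unitary vertex operator algebras, by its $q$-character.

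\begin{thebibliography}{CKLW}

\bibitem[ABD]{ABD} T. Abe, G. Buhl and C. Dong, Rationality, regularity, and $C_2$-cofiniteness, {\em Trans. Amer. Math. Soc.} {\bf 356} (2004), 3391--3402.

\bibitem[AM]{AM} D. Adamovi\'c and A. Milas, Vertex operator algebras associated to modular invariant representations for $A_1^{(1)}$, {\em Math. Res. Lett.} {\bf 2} (1995), 563--575.

\bibitem[BE]{BE} P. Borwein and T. Erd\'elyi, Polynomials and Polynomial Inequalities, {\em Graduate Texts in Math.} {\bf 161}, Springer, 1995.

\bibitem[BR]{BR} O. Bratteli and D. Robinson, Operator Algebras and Quantum Statistical Mechanics 1, second edition, Springer, 1987.

\bibitem[BDL]{BDL} D. Buchholz, C. D'Antoni and R. Longo, Nuclearity and thermal states in conformal field theory, {\em Comm. Math. Phys.} {\bf 270} (2007), 267--293.

\bibitem[Bu]{Bu} G. Buhl, A spanning set for VOA modules, {\em J. Algebra} {\bf 254} (2002), 125--151.

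\bibitem[BCM]{BCM} L. Buisine, H. Casini and L. Martinek, Finding CFTs from spatial positivity of partition functions, arXiv:2610.30234.

\bibitem[CKLW]{CKLW} S. Carpi, Y. Kawahigashi, R. Longo and M. Weiner, From vertex operator algebras to conformal nets and back, {\em Mem. Amer. Math. Soc.} {\bf 254} (2018), no. 1213.

\bibitem[CTW]{CTW} S. Carpi, Y. Tanimoto and M. Weiner, Local energy bounds and strong locality in chiral CFT, {\em Comm. Math. Phys.} {\bf 390} (2022), 169--192.

\bibitem[DLM1]{DLM1} C. Dong, H. Li and G. Mason, Twisted representations of vertex operator algebras, {\em Math. Ann.} {\bf 310} (1998), 571--600.

\bibitem[DLM2]{DLM2} C. Dong, H. Li and G. Mason, Modular-invariance of trace functions in orbifold theory and generalized moonshine, {\em Comm. Math. Phys.} {\bf 214} (2000), 1--56.

\bibitem[DL]{DL} C. Dong and X. Lin, Unitary vertex operator algebras, {\em J. Algebra} {\bf 397} (2014), 252--277.

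\bibitem[DLN]{DLN} C. Dong, X. Lin and S. Ng, Congruence property in conformal field theory, {\em Algebra \& Number Theory} {\bf 9} (2015), 2121--2166.

\bibitem[DR]{DR} C. Dong and L. Ren, Congruence property in orbifold theory, {\em Proc. Amer. Math. Soc.} {\bf 146} (2018), 497--506.

\bibitem[FH]{FH} C. Fewster and S. Hollands, Quantum energy inequalities in two-dimensional conformal field theory, {\em Rev. Math. Phys.} {\bf 17} (2005), 577--612.

\bibitem[FHL]{FHL} I. Frenkel, Y. Huang and J. Lepowsky, On axiomatic approaches to vertex operator algebras and modules, {\em Mem. Amer. Math. Soc.} {\bf 104} (1993).

\bibitem[FLM]{FLM} I. Frenkel, J. Lepowsky and A. Meurman, Vertex Operator Algebras and the Monster, {\em Pure and Applied Math.} {\bf 134}, Academic Press, 1988.

\bibitem[GK]{GK} M. Gaberdiel and C. Keller, Modular differential equations and null vectors, {\em J. High Energy Phys.} {\bf 09} (2008), 079.

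\bibitem[GW]{GW} R. Goodman and N. Wallach, Projective unitary positive-energy representations of ${\rm Diff}(S^1)$, {\em J. Funct. Anal.} {\bf 63} (1985), 299--321.

\bibitem[HT1]{HT1} A. Henriques and J. Tener, A genus zero functorial CFT associated to the vacuum sector of a conformal net, arXiv:2608.24437.

\bibitem[HT2]{HT2} A. Henriques and J. Tener, Integrable VOAs, arXiv:2612.14770.

\bibitem[H]{H} Y. Huang, Vertex operator algebras and the Verlinde conjecture, {\em Commun. Contemp. Math.} {\bf 10} (2008), 103--154.

\bibitem[KW]{KW} V. Kac and M. Wakimoto, A remark on boundary level admissible representations, {\em C. R. Math. Acad. Sci. Paris} {\bf 355} (2017), 128--132.

\bibitem[L]{L} H. Li, Some finiteness properties of regular vertex operator algebras, {\em J. Algebra} {\bf 212} (1999), 495--514.

\bibitem[LX]{LX} R. Longo and F. Xu, Topological sectors and a dichotomy in conformal field theory, {\em Comm. Math. Phys.} {\bf 251} (2004), 321--364.

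\bibitem[Mc]{Mc} R. McRae, On rationality for $C_2$-cofinite vertex operator algebras, arXiv:2108.01898.

\bibitem[R]{R} A. Riesen, Associated varieties of finite-group orbifolds, arXiv:2611.03611.

\bibitem[SY]{SY} J. Sun and R. Yang, Classification and $C_2$-cofiniteness of rational vertex operator algebras generated in low conformal weights, arXiv:2611.06983.

\bibitem[TL]{TL} V. Toledano Laredo, Integrating unitary representations of infinite-dimensional Lie groups, {\em J. Funct. Anal.} {\bf 161} (1999), 478--508.

\bibitem[WY]{WY} H. Wang and J. Yang, Equivalence between rationality and modular invariance under $C_2$-cofiniteness, arXiv:2610.36565.

\bibitem[W]{W} D. Widder, The Laplace Transform, Princeton University Press, 1941.

\bibitem[Z]{Z} Y. Zhu, Modular invariance of characters of vertex operator algebras, {\em J. Amer. Math. Soc.} {\bf 9} (1996), 237--302.

\end{thebibliography}
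\end{document}
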